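# A rigorous Harris criterion and the level domains of random waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bogomolny and Schmit argued from Harris' criterion that the slowly decaying correlations of random waves do not change their percolation properties. We prove a criterion of this kind. For a sum of small independent terms on any finite graph, the level at which a crossing appears is governed by the two-point function alone. An error $\Delta$ in that function moves the level by at most $\sqrt\Delta$, up to logarithms. We deduce that the level domains of random waves have their percolation transition exactly at zero, with no Gaussian or symmetry assumption. This holds for Bessel series whose independent coefficients have more than three moments, and for narrow-band waves inside an arbitrary billiard. The nodal level itself is not covered.

## 1. Introduction

Berry's model [1] represents a highly excited chaotic eigenfunction as a superposition of modes of nearly equal energy with independent random coefficients. In a billiard the modes may be the eigenfunctions in an energy window. In the plane, at unit wavenumber and with $\phi$ the polar angle, one takes

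$$\Psi(x)=\sum_{m\in\mathbb Z}C_mJ_{|m|}(|x|)\,e^{im\phi},\qquad C_{-m}=\overline{C_m}. \tag{1}$$

We assume that $C_0,C_1,\dots$ are independent, with

$$\mathbb EC_m=0,\qquad \mathbb E|C_m|^2=1,\qquad \mathbb EC_m^2=0\ \text{ for } m\ge1. \tag{2}$$

Whatever their laws, the addition theorem for Bessel functions gives

$$\mathbb E\,\Psi(x)\Psi(y)=J_0(|x-y|). \tag{3}$$

Gaussian coefficients give the random plane wave, which we denote by $\Psi_G$.

Bogomolny and Schmit proposed in [2] that nodal domains behave like critical percolation clusters. In [3] they added two claims. The first, based on the heuristic criterion of Harris and Weinrib [4, 5], is that the tail of (3) is irrelevant although it decays only like $|x-y|^{-1/2}$. The second, supported by numerics, is that the level domains, the components of $\{\Psi>\varepsilon\}$, behave like non-critical percolation clusters when $\varepsilon\ne0$.

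The second claim has been established qualitatively for Gaussian waves. Muirhead, Rivera and Vanneuville [6] proved that the critical level of $\Psi_G$ is zero. We shall use the following consequence of their Theorem 1.7: for every $\varepsilon>0$,

$$\mathbb P\big(\{\Psi_G\ge\varepsilon\}\text{ crosses }[0,L]\times[0,3L]\text{ from left to right}\big)\to0\quad(L\to\infty). \tag{4}$$

Muirhead [7] obtained a polynomial rate from a decoupling inequality for Gaussian vectors. Muirhead and Wigman [8] constructed the giant component for Gaussian ensembles on the round sphere.

For non-Gaussian coefficients, universality is known for the mean number of nodal domains [9] and the mean nodal volume [10], which are essentially local quantities. Critical levels of shot noise fields have been compared with Gaussian ones by coupling [11]. We know of no result on the percolation transition for non-Gaussian waves or for general billiards.

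The known arguments rely on Gaussian identities and exact symmetries. The series (1) is in general not stationary, and $\Psi$ need not have the law of $-\Psi$. A billiard usually has no symmetry at all. Local convergence to $\Psi_G$ does not by itself control long paths.

This paper has two aims. In section 2 we prove an inequality of Harris type which compares crossing probabilities using only the two-point function and the size of the individual modes. In section 3 we use it to locate the transition for the series (1) with general coefficients and for random waves in any billiard. In both cases there is one giant domain at each negative level, and all other domains at a fixed non-zero level have polylogarithmic diameter.

## 2. Harris' criterion

Harris' criterion compares a variance with the squared distance from the critical point. In [3] the variance is that of the field averaged over a correlation cell. We use instead the largest change in the two-point function.

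Take a finite connected graph with $N\ge2$ edges, and two disjoint non-empty sets of vertices $A$ and $B$. For real values $u=(u_e)$ on the edges, define the crossing level

$$T(u)=\max_{\gamma:A\to B}\ \min_{e\in\gamma}u_e .$$

Thus $T(u)\ge\ell$ exactly when $\{u\ge\ell\}$ contains a path from $A$ to $B$.

**Theorem 1.** *Let $X=X_0+\sum_{m\ge1}X_m$ be a finite sum of independent centred random vectors indexed by the edges. Suppose that $X_0$ is Gaussian (possibly zero), that $|X_m(e)|\le\delta$ for $m\ge1$, and that $\operatorname{Var}X(e)\le2$. Let $Y$ be a centred Gaussian vector, and put*

$$\Delta=\max_{e,e'}\big|\mathbb EX(e)X(e')-\mathbb EY(e)Y(e')\big| .$$

*For $\beta,s>0$ with $\beta\delta\le\frac12$, set*

$$\kappa=5\beta^2\Delta\log N+48\beta^3\delta,\qquad \omega=Ne^{-\beta s}.$$

*Then, for every real $\ell$,*

$$\mathbb P\big(T(X)\ge\ell+s\big)\le e^{\kappa}(1+\omega)\Big[\mathbb P\big(T(Y)>\ell-s\big)+\omega\Big]. \tag{5}$$

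*The same inequality holds with $X$ and $Y$ exchanged.*

To see the criterion in its usual shape, take $s\le1$ and $\beta=2s^{-1}\log N$, and let $N\to\infty$. If

$$\Delta\ll\frac{s^2}{\log^3N},\qquad \delta\ll\frac{s^3}{\log^3N}, \tag{6}$$

then

$$\mathbb P(T(Y)\ge\ell+2s)-o(1)\le\mathbb P(T(X)\ge\ell)\le\mathbb P(T(Y)\ge\ell-2s)+o(1). \tag{7}$$

The power $s^2$ is optimal, since adding the same Gaussian variable of variance $\Delta$ to every edge moves $T$ by an amount of order $\sqrt\Delta$. The theorem assumes no decay or sign of the correlations.

As an example, let $\Psi_L$ be the stationary centred Gaussian field with covariance

$$J_0(|x|)\,\big(1-|x_1|/L\big)_+\big(1-|x_2|/L\big)_+ . \tag{8}$$

This is a product of positive definite functions, and it vanishes for $|x|_\infty\ge L$. Since $|J_0(t)|\le t^{-1/2}$, it differs from $J_0(|x|)$ by at most

$$|x|^{-1/2}\min\big(1,\sqrt2\,|x|/L\big)\le2L^{-1/2}. \tag{9}$$

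So the correlations of the random plane wave beyond a distance $L\gg s^{-4}\log^6N$ can be erased, at the price of a shift $2s$ in the level.

The proof of Theorem 1 replaces the crossing event by an electrical conductance. The link between the two goes back to Ambegaokar, Halperin and Langer [12]. Smoothing followed by interpolation is the method used for maxima by Chatterjee [13] and by Chernozhukov, Chetverikov and Kato [14]. The point here is that the conductance has derivative bounds nearly as good as those of a smoothed maximum.

**A smooth substitute for the crossing event.** Give the edge $e$ the conductance $\sigma_e=e^{\beta(u_e-\ell)}$, and let $\Sigma$ be the effective conductance between $A$ and $B$. An optimal path has at most $N$ edges, each of conductance at least $e^{\beta(T-\ell)}$. The edges with $u_e\le T$ contain a cut separating $A$ from $B$. Rayleigh's monotonicity principle therefore gives

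$$N^{-1}e^{\beta(T-\ell)}\le\Sigma\le Ne^{\beta(T-\ell)} .$$

The function $F=\Sigma/(1+\Sigma)$ then satisfies

$$(1+\omega)^{-1}\mathbf 1_{\{T\ge\ell+s\}}\le F\le\mathbf 1_{\{T>\ell-s\}}+\omega .$$

Both assertions of the theorem follow once we show that

$$\big|\log\mathbb EF(X)-\log\mathbb EF(Y)\big|\le\kappa . \tag{10}$$

**Derivatives.** Contract $A$ and $B$ to vertices $a$ and $b$. Join $b$ to a new vertex $b'$ by an edge of conductance one. Then $F$ is the effective conductance between $a$ and $b'$.

Orient the edges, and write $\nabla_e$ for the difference along $e$. Let $\Gamma$ be the injective map $w\mapsto(\sqrt{\sigma_e}\,\nabla_ew)_e$, defined on functions vanishing at $a$ and $b'$. Put

$$\Pi=\Gamma(\Gamma^{\mathsf T}\Gamma)^{-1}\Gamma^{\mathsf T},\qquad S=1-2\Pi,\qquad g=(1-\Pi)\mathbf 1_*,$$

where $\mathbf 1_*$ is the unit vector of the added edge. Here $\Pi$ is an orthogonal projection, $S$ is a reflection, and $Sg=g$. Dirichlet's principle says that $F=\|g\|^2$.

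We differentiate with respect to the variables $\log\sigma_e$. A direction $h$ is extended by zero on the added edge, and $H$ denotes the diagonal matrix with entries $h_e$. Along $h$ we have $\dot\Gamma=\frac12H\Gamma$, and hence

$$\dot\Pi=\tfrac12\big[(1-\Pi)H\Pi+\Pi H(1-\Pi)\big].$$

Using $H\mathbf 1_*=0$, we obtain

$$\dot g=\tfrac12SHg,\qquad\|\dot S\|\le\|h\|_\infty . \tag{11}$$

For a second direction $h'$ with matrix $H'$, it follows that

$$DF[h]=\langle g,Hg\rangle,\qquad D^2F[h,h']=\langle SHg,H'g\rangle, \tag{12}$$

$$\big|D^3F[h,h',h']\big|\le\|h\|_\infty\|H'g\|^2+\|h'\|_\infty\|Hg\|\,\|H'g\| . \tag{13}$$

We also need to sum the absolute values of the second derivatives. The next lemma is due to Gurel-Gurevich, Nachmias and Sachdeva [15], who improved an earlier bound of order $\log^2n$ [16]. We include a heat-kernel proof for completeness and claim no novelty for it.

**Lemma 1.** *In a connected network with $n\ge2$ vertices, let $\Pi$ be the orthogonal projection onto the vectors of the form $(\sqrt{\sigma_e}\,\nabla_ew)_e$. Then, for every vector $v$,*

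$$\sum_{e,e'}|v_e|\,|\Pi_{ee'}|\,|v_{e'}|\le2\|v\|^2\log n .$$

*Proof.* Loops may be discarded. By continuity and scaling, assume $v_e>0$ and $\|v\|=1$. Put $\mu(x)=\sum_{e\ni x}v_e^2$, a measure of total mass $2$.

Consider the walk that leaves $x$ along $e$ at rate $\sigma_e/\mu(x)$. Let $p_t(x,y)$ be its symmetric transition density with respect to $\mu$. Integration in time inverts the Laplacian on functions of sum zero, so

$$\Pi_{ee'}=\sqrt{\sigma_e\sigma_{e'}}\int_0^\infty\nabla_e\nabla_{e'}p_t\,dt,$$

with one difference taken in each variable. Write $p_{2t}(x,y)=\sum_z\mu(z)p_t(z,x)p_t(z,y)$. The sum in the lemma is then at most

$$2\sum_z\mu(z)\int_0^\infty\Big(\sum_ev_e\sqrt{\sigma_e}\,|\nabla_ep_t(z,\cdot)|\Big)^2dt .$$

Now use Cauchy–Schwarz and the inequality $(p-p')^2\le\frac12(p+p')(p-p')\log(p/p')$. Since $\sum_x\mu(x)p_t(z,x)=1$, the square is at most

$$\frac12\sum_e\sigma_e\,\nabla_ep_t\,\nabla_e\log p_t=-\frac12\frac d{dt}\sum_x\mu(x)\,p_t(z,x)\log p_t(z,x).$$

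The last sum decreases from $-\log\mu(z)$ to $-\log2$. The total is therefore at most $\sum_z\mu(z)\log(2/\mu(z))$. This is twice the entropy of $\mu/2$, so it is at most $2\log n$. ∎

Our $\Pi$ is the projection of Lemma 1 for the network with $a$ and $b'$ identified, which has $n\le N+1$ vertices. By (12), $\partial_e\partial_{e'}F=g_eS_{ee'}g_{e'}$. Hence

$$\sum_{e,e'}|\partial_e\partial_{e'}F|\le(1+4\log n)F\le10F\log N . \tag{14}$$

**Interpolation.** Take $X$ and $Y$ independent. For $0\le t\le1$ put

$$Z_t=\sqrt t\,X+\sqrt{1-t}\,Y,\qquad\Phi(t)=\mathbb EF(Z_t).$$

All derivatives used below are bounded, by (12), (13) and $F\le1$.

Fix $0<t<1$ and $m\ge1$. Put $h=\beta\sqrt t\,X_m$, and let $h'$ be a copy of $h$ independent of everything else. The term $X_m$ contributes $(2t)^{-1}\mathbb E\,DF[h]$ to $\Phi'(t)$. We claim that, with all derivatives evaluated at $Z_t$,

$$\big|\mathbb E\,DF[h]-\mathbb E\,D^2F[h',h']\big|\le48\beta\delta\ \mathbb E\|H'g\|^2 . \tag{15}$$

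Let a subscript $\theta\in[0,1]$ mean that $X_m$ is replaced by $\theta X_m$ in $Z_t$. Both $\|h\|_\infty$ and $\|h'\|_\infty$ are at most $\beta\delta\le\frac12$. Integrating (11) gives

$$\|Hg_\theta\|\le2\|Hg_0\|,\qquad\|H'(g_\theta-g_0)\|\le\tfrac12\|Hg_0\| .$$

The vector $g_0$ is independent of $(h,h')$, so $\mathbb E\|Hg_0\|^2=\mathbb E\|H'g_0\|^2$. Call this number $q^2$. The triangle inequality in $L^2$ yields

$$\mathbb E\|Hg_\theta\|^2\le4q^2,\qquad\mathbb E\|H'g_\theta\|^2\le4q^2,\qquad q^2\le4\,\mathbb E\|H'g_1\|^2 .$$

By Taylor's formula,

$$DF_1[h]=DF_0[h]+D^2F_0[h,h]+\int_0^1(1-\theta)\,D^3F_\theta[h,h,h]\,d\theta,$$

$$D^2F_1[h',h']=D^2F_0[h',h']+\int_0^1D^3F_\theta[h,h',h']\,d\theta .$$

The term $DF_0[h]$ has mean zero, and the two second derivatives at $\theta=0$ have equal means. By (13), the two remainders have means of size at most $4\beta\delta q^2$ and $8\beta\delta q^2$. This proves (15).

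We now sum over $m$. Since $h'$ is independent of $Z_t$,

$$\sum_m\mathbb E\|H'g\|^2=t\beta^2\sum_e\sum_{m\ge1}\operatorname{Var}X_m(e)\ \mathbb Eg_e^2\le2t\beta^2\Phi(t).$$

For $X_0$ and $Y$, Gaussian integration by parts gives the second-derivative terms with no error. Altogether,

$$\Big|\Phi'(t)-\frac{\beta^2}2\sum_{e,e'}\big(\mathbb EX(e)X(e')-\mathbb EY(e)Y(e')\big)\,\mathbb E\,\partial_e\partial_{e'}F\Big|\le48\beta^3\delta\,\Phi(t).$$

With (14) this gives $|\Phi'|\le\kappa\Phi$. Integrating over $t$ proves (10), and hence Theorem 1. ∎

## 3. Level domains and non-critical percolation

We first state the result in the plane. It covers random phases, and also skewed or discrete coefficients.

**Theorem 2.** *Let $\Psi$ be the series (1), with independent coefficients satisfying (2) and $\sup_m\mathbb E|C_m|^p<\infty$ for some $p>3$. Almost surely, the following hold for every $\varepsilon>0$.*

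1. *All components of $\{\Psi>\varepsilon\}$ are bounded.*
2. *The set $\{\Psi>-\varepsilon\}$ has exactly one unbounded component.*
3. *As $|x|\to\infty$, a bounded component of either set that contains $x$ has diameter $O(\log^{12}|x|)$.*

Next let $\Omega$ be any bounded connected open set in the plane. Let $\psi_j$ be real orthonormal Dirichlet eigenfunctions, with eigenvalues $k_j^2$. Define

$$\Psi(x)=\Big(\frac{2\pi}{kW}\Big)^{1/2}\sum_{k\le k_j\le k+W}C_j\psi_j(x). \tag{16}$$

**Theorem 3.** *Let the $C_j$ be real and independent, with mean zero, variance one, and $\sup_j\mathbb Ee^{\alpha|C_j|}<\infty$ for some $\alpha>0$. Suppose that*

$$\log^{18}k\le W\le k/\log^{18}k .$$

*Fix $\varepsilon>0$ and a compact set $K\subset\Omega$. There is $c>0$ such that, for large $k$, the following hold with probability at least $1-e^{-c\log^2k}$.*

1. *One component of $\{\Psi>-\varepsilon\}$ passes within distance $O(k^{-1}\log^{12}k)$ of every point of $K$.*
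2. *Every other component of $\{\Psi>-\varepsilon\}$ that meets $K$, and every component of $\{\Psi>\varepsilon\}$ that meets $K$, has diameter $O(k^{-1}\log^{12}k)$.*

Nothing is assumed about the classical dynamics in $\Omega$. The powers of the logarithm have not been optimised.

**Crossing one rectangle.** For a rectangle $Q$ with sides $r$ and $3r$, let $T_Q(X)$ be the supremum of $\min_\gamma X$ over paths $\gamma$ in $Q$ joining the two long sides. We call such paths short crossings.

**Proposition 1.** *For each $\varepsilon\in(0,1)$ there is $c>0$ such that the following holds for all large $M$. Let $M^{12}\le r\le2M^{12}$. Let $X=\sum_mX_m$ be a finite sum of independent centred random functions on $Q$, such that for all $x,y\in Q$*

$$\big|\mathbb EX(x)X(y)-J_0(|x-y|)\big|\le M^{-5},\qquad|X_m(x)|\le M^{-6},\qquad|X(x)-X(y)|\le e^M|x-y| . \tag{17}$$

*Then $\mathbb P(T_Q(X)\ge\varepsilon)\le e^{-cM^2}$.*

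*Proof.* Take a square lattice containing the corners of $Q$, with mesh $\eta\in[e^{-2M},2e^{-2M}]$. Give each edge the value of the field at its midpoint, and write $T^\eta$ for the lattice crossing level.

A lattice path is itself a path, and any path can be followed along the edges of the cells it meets. Therefore $|T^\eta-T|\le4e^{-M}$ for a field with Lipschitz constant $e^M$.

Choose a multiple $L$ of $\eta$ in $[M^{10},2M^{10}]$. We apply Theorem 1 twice, with $s=\varepsilon/10$ and $\beta=M^2$. In both applications $N\le e^{5M}$, $\delta\le M^{-6}$, and $\Delta\le3M^{-5}$ by (9). Hence

$$\kappa\le123,\qquad\omega\le e^{5M-sM^2}.$$

*From $\Psi_G$ to $\Psi_L$.* Let $Q'$ be an $L\times3L$ lattice rectangle. Stationarity and smoothness give $\mathbb E\sup_{Q'}|\nabla\Psi_G|^2=O(L^2)$. So $\Psi_G$ has Lipschitz constant at most $e^M$ on $Q'$, with probability tending to one. By (4), $\mathbb P(T^\eta_{Q'}(\Psi_G)>2s)\to0$. Theorem 1 with $\ell=3s$ then gives

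$$\mathbb P\big(T^\eta_{Q'}(\Psi_L)\ge4s\big)\to0\qquad(M\to\infty). \tag{18}$$

*From scale $L$ to scale $r$.* Tile the plane by $L\times L$ lattice squares. Call a tile bad if a lattice path on which $\Psi_L\ge4s$ joins it to the boundary of the concentric square of side $3L$. Such a path contains a short crossing of one of four $L\times3L$ rectangles. By (18), a tile is bad with probability $\pi_M\to0$.

Tiles whose indices agree modulo $5$ in both coordinates are bad independently, because $\Psi_L$ has range $L$.

Suppose that $Q$ has a short lattice crossing at level $4s$. Every tile it meets is bad. These tiles contain a self-avoiding chain of $j=\lfloor r/L\rfloor\ge M^2/3$ tiles, with consecutive tiles touching, which starts on a long side of $Q$. There are $O(j8^j)$ such chains. In each, at least $j/25$ tiles lie in one class modulo $5$. Thus, for large $M$,

$$\mathbb P\big(T_Q^\eta(\Psi_L)\ge4s\big)\le O\big(j\,8^j\pi_M^{j/25}\big)\le e^{-M^2/3}.$$

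*From $\Psi_L$ to $X$.* Theorem 1 with $\ell=5s$ gives

$$\mathbb P\big(T_Q^\eta(X)\ge6s\big)\le2e^{123}\big(e^{-M^2/3}+e^{5M-sM^2}\big).$$

Since $6s+4e^{-M}<\varepsilon$, the proposition follows. ∎

It matters that the error in (5) is multiplicative. An additive error of the size of $\Delta$ would not survive the union bounds below.

**From rectangles to domains.** Let $D$ be a square divided into cells of side $r$. A grid rectangle is a row or column of three consecutive cells. Call $D$ *good* if every grid rectangle $Q$ satisfies

$$T_Q(\Psi)<\varepsilon\qquad\text{and}\qquad T_Q(-\Psi)<\varepsilon .$$

**Lemma 2.** *Let $\Psi$ be continuous and let $U$ be a connected set. Suppose that each $x\in U$ has a good square $D_x$, with cell size $r_x\ge1$, which contains the disc of radius $100r_x$ about $x$. Suppose also that $r_x\le3r_y$ whenever $|x-y|\le1$.*

*Then one component of $\{\Psi>-\varepsilon\}$ passes within $3r_x$ of every $x\in U$. Any other component of $\{\Psi>-\varepsilon\}$, and any component of $\{\Psi>\varepsilon\}$, that contains a point $x\in U$ lies within distance $3r_x$ of $x$.*

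*Proof.* Consider a path of diameter at least $3r$ in a good square $D$. Stop it when its horizontal or vertical extent first equals $2r$. It has then crossed a full column of cells within three rows, or a full row within three columns. So it contains a short crossing of a grid rectangle. In particular it cannot lie in $\{\Psi>\varepsilon\}$.

By planar duality, $T_Q(-\Psi)<\varepsilon$ implies that $\{\Psi>-\varepsilon\}$ crosses $Q$ in the long direction. Choose one long crossing for each grid rectangle. The crossings of a horizontal and a vertical rectangle with a common cell intersect. Their union is therefore a path-connected subset of $\{\Psi>-\varepsilon\}$, which we call the net of $D$. By the first paragraph, the net meets every path in $D$ of diameter at least $3r$.

The net of $D_x$ thus comes within $3r_x$ of $x$, and it also leaves the disc of radius $20r_x$ about $x$. So it contains a path of diameter at least $17r_x$ inside that disc. If $y\in U$ and $|x-y|\le1$, this path lies in $D_y$ and meets the net of $D_y$. As $U$ is connected, all the nets lie in one component.

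Finally, a component that contains $x$ and leaves the disc of radius $3r_x$ about $x$ contains a path of diameter at least $3r_x$ in $D_x$. This is impossible for $\{\Psi>\varepsilon\}$. For $\{\Psi>-\varepsilon\}$ it forces the component to meet the net. ∎

It remains to verify (17) for the two models. In each case we truncate the coefficients at a height $b$, replacing $C_m$ by

$$\widetilde C_m=C_m\mathbf 1_{\{|C_m|\le b\}}-\mathbb E\big[C_m\mathbf 1_{\{|C_m|\le b\}}\big]. \tag{19}$$

**Proof of Theorem 2.** A square that is good for $\varepsilon$ is good for all larger values. It therefore suffices to show, for each rational $\varepsilon\in(0,1)$, that Lemma 2 applies almost surely outside a bounded region.

Let $R$ be a large power of two, and work in the region $R\le|x|_\infty\le8R$. There we have

$$|J_m(|x|)|\le R^{-1/3}\quad(m\ge0),\qquad|J_m(|x|)|\le0.82^{\,m}\quad(m>20R). \tag{20}$$

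The first estimate follows from Landau's bound $|J_m(t)|\le0.79\,t^{-1/3}$ [17]. The second follows from $|J_m(t)|\le(t/2)^m/m!$.

Choose $\gamma$ with $1/p<\gamma<1/3$, and put $b=R^\gamma$ and $M=2\log R$. Let $X$ be the series (1) restricted to $|m|\le20R$, with coefficients (19). The terms $m$ and $-m$ together form one summand. The three conditions in (17) hold for large $R$:

- Truncation changes the second moments of the coefficients by $O(b^{2-p})$. Since $\sum_{m\in\mathbb Z}J_m^2=1$, the covariance of $X$ is $J_0+O(b^{2-p})$.
- By (20), each summand is $O(R^{\gamma-1/3})$.
- Each mode is an average of plane waves of modulus one and unit wavenumber, so its gradient is bounded by one. Hence $X$ has Lipschitz constant $O(Rb)\le e^M$.

The probability that $|C_m|>b$ for some $m\le20R$ is $O(R^{1-p\gamma})$, which is summable over dyadic $R$. Also $|C_m|\le m$ for all large $m$, almost surely. The means subtracted in (19) are $O(b^{1-p})=O(R^{-2/3})$. By Borel–Cantelli, Cauchy–Schwarz and (20), almost surely for all large $R$,

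$$|\Psi-X|=O\big(R^{-2/3}R^{1/2}\big)<\varepsilon/2$$

throughout the region.

Given $x$ far from the origin, choose $R$ with $2R\le|x|_\infty<4R$. Let $D_x$ be the square of side $R$ centred at a point of $\frac R4\mathbb Z^2$ nearest to $x$. It lies in the region above, and $x$ is at distance at least $3R/8$ from its boundary. Choose a cell size in $[M^{12},2M^{12}]$ that depends only on $R$ and divides $R$.

For each $R$ these squares contain $O(R^2)$ grid rectangles. Apply Proposition 1 to $X$ and $-X$ at level $\varepsilon/2$. The probability that any of these rectangles fails is $O(R^2e^{-c\log^2R})$, which is summable. So almost surely $D_x$ is good for $\Psi$ whenever $|x|$ is large.

Lemma 2, with $U$ the exterior of a large square, now gives all three assertions. ∎

For uniformly bounded coefficients one can also approach the nodal level. In the region $R\le|x|_\infty\le8R$, (20) gives $\delta=O(R^{-1/3})$, and the terms with $|m|>20R$ are exponentially small. On any graph placed there with polynomially many edges, (7) therefore compares $\Psi$ with $\Psi_G$ for $s=R^{-1/9}\log^2R$.

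**Proof of Theorem 3.** We may assume $\varepsilon<1$. Choose a connected compact set $U$ with $K\subset U\subset\Omega$, and a small $d>0$. For $x\in U$, let $D_x$ be the square of side $d$ centred at a point of $\frac d4\mathbb Z^2$ nearest to $x$. These finitely many squares lie in a compact set $K'\subset\Omega$. Put $d'=\operatorname{dist}(K',\partial\Omega)$.

Let $\varphi$ be an even Schwartz function whose Fourier transform is supported in $(-d',d')$. Then $\varphi(\sqrt{-\nabla^2})$ is a superposition of wave propagators at times shorter than $d'$. Waves starting in $K'$ do not reach the boundary in that time, so the kernel agrees on $K'$ with that of the whole plane:

$$\sum_j\varphi(k_j)\psi_j(x)\psi_j(y)=\frac1{2\pi}\int_0^\infty\varphi(q)J_0(q|x-y|)\,q\,dq,\qquad x,y\in K'. \tag{21}$$

Fix an everywhere positive function $\rho$ of this kind, with integral one. Taking $\varphi(q)=\rho(q-\lambda)+\rho(q+\lambda)$ in (21) gives

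$$\sum_{|k_j-\lambda|\le1}\psi_j(x)^2=O(1+\lambda),\qquad x\in K',\ \lambda\ge0. \tag{22}$$

Next put $I=[k,k+W]$ and $\varphi=\rho*(\mathbf 1_I+\mathbf 1_{-I})$. For $q\ge0$,

$$\varphi(q)-\mathbf 1_I(q)=O\big((1+\operatorname{dist}(q,\partial I))^{-4}\big).$$

By (22) and Cauchy–Schwarz, replacing $\varphi$ by $\mathbf 1_I$ changes each side of (21) by $O(k)$. Since $|J_0'|\le1$, the wave (16) satisfies

$$\mathbb E\Psi(x)\Psi(y)=J_0(k|x-y|)+O\Big(\frac1W+\frac Wk+W|x-y|\Big). \tag{23}$$

Now measure lengths in units of $1/k$. Put $M=5\log k$ and $b=\log^2k$, and let $X$ be the wave with coefficients (19). Choose $r\in[M^{12},2M^{12}]$ dividing $kd$.

The sum has $O(k^2)$ terms, by comparison of the eigenvalues with those of a square containing $\Omega$. Truncation changes the means and variances of the coefficients by $O(e^{-\alpha b/2})$. Except with probability $O(k^2e^{-\alpha b})$, no coefficient exceeds $b$, and then $|\Psi-X|<\varepsilon/2$ on $K'$.

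The conditions (17) hold on every grid rectangle for large $k$:

- By (23), the covariance error is $O(1/W+rW/k)=O(\log^{-6}k)$.
- By (22), each summand is $O(bW^{-1/2})=O(\log^{-7}k)$.
- Interior elliptic estimates give $|\nabla\psi_j|=O(k^2)$ on $K'$ in the original units. So $X$ has Lipschitz constant at most $k^5=e^M$.

Apply Proposition 1 to $X$ and $-X$ at level $\varepsilon/2$, in each of the $O(k^2)$ grid rectangles. All the squares $D_x$ are then good, except with probability $e^{-c\log^2k}$. Lemma 2 completes the proof. ∎

## 4. Conclusion

Theorem 1 gives a precise sense to the claim that long-range correlations are unessential. Up to logarithms, correlations of size $\Delta$ cannot move a crossing level by more than $\sqrt\Delta$, whatever their range or sign. The law of the coefficients is equally unessential when the individual modes are small. Theorems 2 and 3 then show that the transition at level zero belongs to Berry's model with general independent coefficients, both in the plane and inside any billiard.

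We have not proved the conjecture of [2, 3] on nodal domains, nor the values of the critical exponents. Our criterion uses the size of the tail of $J_0$ and ignores its oscillation. Cutting the tail at distance $L$ costs a shift of about $L^{-1/4}$ in the level, whereas the critical window at that scale is expected to have width $L^{-3/4}$. Reaching the nodal level by this route would require a version of Theorem 1 that retains the cancellations identified in [3].

## References

[1] M. V. Berry, Regular and irregular semiclassical wavefunctions, *J. Phys. A* **10** (1977) 2083.

[2] E. Bogomolny and C. Schmit, Percolation model for nodal domains of chaotic wave functions, *Phys. Rev. Lett.* **88** (2002) 114102.

[3] E. Bogomolny and C. Schmit, Random wave functions and percolation, *J. Phys. A* **40** (2007) 14033; arXiv:0708.4335.

[4] A. B. Harris, Effect of random defects on the critical behaviour of Ising models, *J. Phys. C* **7** (1974) 1671.

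[5] A. Weinrib, Long-range correlated percolation, *Phys. Rev. B* **29** (1984) 387.

[6] S. Muirhead, A. Rivera and H. Vanneuville, with an appendix by L. Köhler-Schindler, The phase transition for planar Gaussian percolation models without FKG, *Ann. Probab.* **51** (2023); arXiv:2010.11770.

[7] S. Muirhead, A sprinkled decoupling inequality for Gaussian processes and applications, arXiv:2302.06309.

[8] S. Muirhead and I. Wigman, The giant component of excursion sets of spherical Gaussian ensembles: existence, uniqueness, and volume concentration, arXiv:2406.09659.

[9] A. Sartori, On the universality of the Nazarov–Sodin constant, arXiv:2208.04208.

[10] Z. Kabluchko, A. Sartori and I. Wigman, Expected nodal volume for non-Gaussian random band-limited functions, arXiv:2102.11689.

[11] R. Lachièze-Rey and S. Muirhead, Asymptotics for the critical level and a strong invariance principle for high intensity shot noise fields, *Ann. Inst. H. Poincaré Probab. Statist.* **59** (2023).

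[12] V. Ambegaokar, B. I. Halperin and J. S. Langer, Hopping conductivity in disordered systems, *Phys. Rev. B* **4** (1971) 2612.

[13] S. Chatterjee, An error bound in the Sudakov–Fernique inequality, preprint (2005).

[14] V. Chernozhukov, D. Chetverikov and K. Kato, Gaussian approximations and multiplier bootstrap for maxima of sums of high-dimensional random vectors, *Ann. Statist.* **41** (2013) 2786.

[15] O. Gurel-Gurevich, A. Nachmias and S. Sachdeva, A tight bound on localization of electrical flows, preprint (2026).

[16] A. Schild, S. Rao and N. Srivastava, Localization of electrical flows, *Proc. 29th ACM–SIAM Symposium on Discrete Algorithms* (2018).

[17] L. J. Landau, Bessel functions: monotonicity and bounds, *J. London Math. Soc.* **61** (2000) 197.
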